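\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Guts}{Guts}
\DeclareMathOperator{\artanh}{artanh}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\Mag}{M_{\mathrm{mag}}}
\newcommand{\Vm}{V_{\mathrm{mag}}}
\def\spl{\backslash\backslash}

\begin{document}

\title[The Minimal Volume Hyperbolic 3-Manifold with 3 Cusps]{The Magic Manifold is the Minimal Volume Orientable Hyperbolic 3-Manifold with 3 Cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
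We prove that the complement of the 3-chain link, of volume $5.33\ldots$, is the unique orientable hyperbolic 3-manifold with 3 cusps of least volume. This is the 3-cusped case of a conjecture of Agol. We also prove Zhang's conjecture that $5.33\ldots$ is the least volume of an acylindrical taut sutured manifold. For 3-cusped manifolds in which every second homology class is libroid, we raise Zhang's lower bound $5.49\ldots$ to the sharp value $7.32\ldots$.
\end{abstract}

\maketitle

\section{Introduction}

By the work of J{\o}rgensen and Thurston \cite[Chapter 6]{Th79}, for each $n$ there is a least volume among orientable hyperbolic 3-manifolds with $n$ cusps. We write $V_3=1.01\ldots$ and $V_8=3.66\ldots$ for the volumes of the regular ideal tetrahedron and octahedron.

For $n=0$ the least volume is $0.94\ldots$, by Gabai, Meyerhoff and Milley \cite{GMM}. For $n=1$ it is $2V_3$, by Cao and Meyerhoff \cite{CM}. For $n=2$ it is $V_8$, by Agol \cite{Ag}, and for $n=4$ it is $2V_8$, by Yoshida \cite{Yo}.

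Agol \cite[Section 4]{Ag} conjectured that for $3\le n\le 10$ the minimum is attained by a minimally twisted hyperbolic chain link. For $n=3$ the candidate is the complement of the alternating 3-chain link $6^3_1$. It is known as the \emph{magic manifold}, and we denote it by $\Mag$. Its volume is
\[
\Vm=5.33348\ldots
\]
(see \cite[Example 6.8.1]{Th79}). To our knowledge, the best general lower bound for 3 cusps has been the bound $V_8$ that follows from Agol's theorem.

The closest earlier work is that of Zhang \cite{Zh}. He calls a class in $H_2(M,\partial M)$ \emph{libroid} if its sutured guts, in the sense of \cite{AZ}, consist of solid tori and $T^2\times I$'s. He shows that a 3-cusped manifold all of whose classes are libroid has volume at least $1.5V_8=5.49\ldots$ \cite[Theorem 1.3]{Zh}. This reduces the 3-cusped problem to a conjecture on the volume of acylindrical sutured manifolds \cite[Conjecture 1.4]{Zh}.

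In this paper we settle the 3-cusped problem.

\begin{theorem}\label{thm:main}
Let $M$ be an orientable hyperbolic 3-manifold of finite volume with 3 cusps. Then $\Vol(M)\ge \Vm$, with equality if and only if $M$ is isometric to $\Mag$.
\end{theorem}

The geometric half of the proof establishes Zhang's conjecture and finds all the minimizers.

\begin{theorem}\label{thm:sutured}
Let $(N,R_+,R_-,\gamma)$ be a connected taut sutured manifold with $R_\pm\neq\emptyset$. Suppose that $N\setminus\gamma$ has a complete hyperbolic structure of finite volume with totally geodesic boundary. Then $\Vol(N)\ge\Vm$. Up to isometry, equality holds for exactly two manifolds, and both are obtained by cutting $\Mag$ along a 3-punctured sphere.
\end{theorem}

The topological half gives the optimal form of Zhang's theorem.

\begin{theorem}\label{thm:libroid}
Let $M$ be an orientable hyperbolic 3-manifold of finite volume with 3 cusps. If every nonzero class in $H_2(M,\partial M)$ is libroid, then $\Vol(M)\ge 2V_8$. The Borromean rings complement attains this bound.
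\end{theorem}

Our topological argument combines two known ideas. From \cite{Ag} we take the use of annular compressions to put a cusp into the guts of a surface. From \cite[Section 7]{Zh} we take the idea of following a slope on one cusp through a plane of homology classes, and then intersecting the planes that belong to two cusps. What we follow is a different and simpler property: that some norm-minimizing surface has oppositely oriented boundary curves on the cusp. Proposition \ref{prop:persist} shows that this property persists until an acylindrical sutured manifold appears. It replaces the analysis of library bundles, and no result of \cite{Zh} or \cite{AZ} is used in our proofs.

Our geometric argument estimates volume by a collar of the geodesic boundary, controlled by the disk packing that the boundary planes project onto each other. This method goes back to Kojima and Miyamoto \cite{KM} and Basmajian \cite{Ba}; see also DeBlois and Shalen \cite{DS}. The new point is that, in a sutured manifold, every arc between cusps of $R_-$ produces two disks in the packing of $R_+$. If three arcs produce the same disks, the manifold is rigid. Otherwise there are enough disks to push the volume above $\Vm$. The numerical work consists of a few evaluations of square roots and logarithms, which are listed in the text.

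\medskip
{\bf Organization.}

Section \ref{sec:pared} recalls pared guts and the volume estimates that we quote.

In Section \ref{sec:tight}, we study how norm-minimizing surfaces and their guts meet a cusp.

In Section \ref{sec:three}, we find an acylindrical sutured manifold in every 3-cusped manifold of volume less than $2V_8$, and we prove Theorem \ref{thm:libroid}.

In Section \ref{sec:volume}, which is independent of Sections \ref{sec:tight} and \ref{sec:three}, we prove Theorem \ref{thm:sutured}.

In Section \ref{sec:main}, we prove Theorem \ref{thm:main}.

\section{Pared Guts and Volume}\label{sec:pared}

Throughout, $M$ is a compact orientable 3-manifold whose interior is hyperbolic of finite volume. Let $X\subset M$ be a nonempty two-sided essential surface, possibly disconnected. Put $N=M\spl X$ and $P=\partial M\spl\partial X$, and let $\partial_0N$ be the closure of $\partial N\setminus P$. Then $(N,P)$ is a pared manifold \cite[Lemma 3.2]{Ag}. Its characteristic annuli cut it into pieces of four kinds \cite[Theorem 2.4]{Yo}: $T^2\times I$'s, solid tori, $I$-bundles over surfaces of negative Euler characteristic, and acylindrical pared manifolds. The $I$-bundles form the \emph{window}, and the acylindrical pieces form the \emph{guts} $G=\Guts(X)$.

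The guts have a hyperbolic structure of finite volume with totally geodesic boundary $\partial_0G=G\cap\partial_0N$. The remaining annuli and tori of $\partial G$ are the \emph{cusps} of $G$. Each is a component of $P$ or an essential annulus in $(N,\partial_0N)$. The double of $G$ is the union of the hyperbolic pieces of the double of $N$ along $\partial_0N$.

\begin{theorem}[{\cite[Theorem 9.1]{AST}, \cite[Theorem 5.5]{CFW}}]\label{thm:AST}
We have $\Vol(M)\ge\Vol(\Guts(X))$.
\end{theorem}

\begin{theorem}[{\cite{Mi}; see \cite[Theorem 2.6]{Yo}}]\label{thm:Miyamoto}
A hyperbolic 3-manifold $L$ of finite volume with totally geodesic boundary satisfies $\Vol(L)\ge\frac{V_8}{2}|\chi(\partial L)|$.
\end{theorem}

The geodesic boundary of each component of $G$ has even and negative Euler characteristic. So the two theorems give the following.

\begin{lemma}\label{lem:small}
If $\Vol(M)<2V_8$ and $G=\Guts(X)$ is nonempty, then $G$ is connected and $\chi(\partial_0G)=-2$. In particular $G$ has at most three annular cusps.
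\end{lemma}

A \emph{compressing annulus} for $X$ is an embedded incompressible annulus that runs from a non-peripheral curve of $X$ to $\partial M$ and is otherwise disjoint from $X$. Surgery of $X$ along it is an \emph{annular compression}. This preserves $\chi(X)$ and adds two boundary curves.

\begin{lemma}[{\cite[proof of Theorem 3.4]{Ag}, \cite[Lemma 2.10]{Yo}}]\label{lem:dichotomy}
Suppose that no compressing annulus for $X$ ends on the torus $T\subset\partial M$. Then each component $A$ of $P$ lying in $T$ is either a cusp of $\Guts(X)$ or an annulus in the vertical boundary of the window.
\end{lemma}

In the second case, choose an essential arc in the base of the window with both ends on the circle under $A$. We call the disk over this arc a \emph{rectangle at $A$}. Its two vertical sides cross $A$, and its two horizontal sides are essential arcs in $X$.

We will also use the theorem of Adams \cite{Ad} that an essential 3-punctured sphere in $M$ is isotopic to a totally geodesic one.

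\section{Norm-Minimizing Surfaces and Their Guts}\label{sec:tight}

We write $\|\cdot\|$ for the Thurston norm on $H_2(M,\partial M;\Q)$. It is nondegenerate, and its unit ball is a rational polyhedron \cite{Th86}.

\begin{definition}
A nonempty, oriented, properly embedded surface $X$ is \emph{tight} if all its components have negative Euler characteristic and $-\chi(X)=\|[X]\|$. It is \emph{saturated} if it is tight and has no compressing annulus. We say that $X$ \emph{carries} a rational class $z$ if $[X]$ is a positive multiple of $z$.

Suppose that $X$ meets a torus $T\subset\partial M$. It is \emph{coherent on $T$} if the curves of $\partial X\cap T$ all have the same direction, and \emph{incoherent on $T$} otherwise. An annulus of $T\spl\partial X$ is \emph{incoherent} if it lies between two curves of opposite directions.
\end{definition}

Every nonzero class is carried by a tight surface. A tight surface is essential, and none of its components is null-homologous. Its coorientation divides $\partial_0(M\spl X)$ into two copies $R_+$ and $R_-$ of $X$. An annular cusp of the guts is a \emph{suture} if it joins $R_+$ to $R_-$. An annulus of $P$ joins $R_+$ to $R_-$ unless it is incoherent.

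An annular compression of a tight surface is a tight surface in the same class, and it keeps all the old boundary curves. Since the number of boundary curves is at most $3|\chi(X)|$, finitely many annular compressions make $X$ saturated. We call this \emph{saturating} $X$. The inverse operation is \emph{tubing} $X$ along an incoherent annulus, which also preserves the class and tightness.

Let $\tilde M$ be the universal cover of $M$. A \emph{sheet} of a surface is a component of its preimage in $\tilde M$. A sheet of a tight surface is simply connected, separates $\tilde M$, and meets each component of $\partial\tilde M$ in at most one line.

\begin{lemma}\label{lem:sheets}
Suppose that two sheets $\Pi,\Pi'$ of a tight surface both meet two distinct components $E,E'$ of $\partial\tilde M$. Then the lines $\Pi\cap E$ and $\Pi'\cap E$ have the same direction.
\end{lemma}

\begin{proof}
Suppose not. A sheet that meets one of $E,E'$ between $\Pi$ and $\Pi'$ separates $\Pi$ from $\Pi'$, so it also meets the other between them. We may therefore assume that the lines of $\Pi$ and $\Pi'$ are adjacent on both $E$ and $E'$. The two strips between these lines project to incoherent annuli $A$ and $A'$. Their boundary curves all lie in $R_+$ or all lie in $R_-$, so either $A=A'$ or they do not abut a common curve of the surface. Tubing along them gives a tight surface. One of its sheets contains $\Pi$ and $\Pi'$ joined by two strips, and so is not simply connected. This is a contradiction.
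\end{proof}

\begin{lemma}[{Cf. \cite[Lemma 3.3]{Ag}}]\label{lem:incoherent}
If $X$ is saturated and incoherent on $T$, then $T$ contains at least two annular cusps of $\Guts(X)$.
\end{lemma}

\begin{proof}
There are at least two incoherent annuli in $T$. A lift of a rectangle at one of them would contradict Lemma \ref{lem:sheets}. Now apply Lemma \ref{lem:dichotomy}.
\end{proof}

Given surfaces $S$ and $X$, call a torus of $\partial M$ \emph{compatible} if $S$ and $X$ have the same boundary slope on it, or if one of them misses it. Let $Y_n$ denote the oriented double curve sum of $X$ with $n$ parallel copies of $S$.

\begin{lemma}\label{lem:sum}
Let $S$ and $X$ be saturated, with $\|[S]+[X]\|=\|[S]\|+\|[X]\|$. After an isotopy, $\partial S$ and $\partial X$ are disjoint on the compatible tori, and the following holds for every $n\ge1$. The components of $Y_n$ of negative Euler characteristic form a tight surface homologous to $Y_n$, and no other component meets a compatible torus.
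\end{lemma}

\begin{proof}
Isotope the surfaces to minimize first $|\partial S\cap\partial X|$ and then the number of components of $S\cap X$. Every arc and circle of $S\cap X$ is then essential in both surfaces. The surface $Y_n$ is a union of patches of $X$ and of copies of $S$, joined along seams. No patch is a disk cut off by a single seam, so $Y_n$ has no sphere or disk component. The norm is linear on the cone spanned by $[S]$ and $[X]$, so $-\chi(Y_n)=\|[Y_n]\|$. Annuli and tori are null-homologous. It remains to show that no annulus component $Z$ meets a compatible torus $T$.

No seam ends on $T$, so all seams of such a $Z$ are core circles. There is at least one, since neither $S$ nor $X$ has an annulus component. Consider the patch of $Z$ that meets $T$. By symmetry we may suppose that it is an annulus $A_X\subset X$, running from $T$ to a circle $\delta\subset S\cap X$, with interior disjoint from $S$. As $S$ is saturated, $\delta$ cuts off a boundary collar $A_S\subset S$. The annulus $A_X\cup A_S$ is incompressible, so it is parallel into $T$ across a solid torus $V$. The surface $S$ misses the interior of $V$, because otherwise it would have an annulus component. Pushing $A_S$ across $V$ and just past $A_X$ now reduces $S\cap X$, a contradiction.
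\end{proof}

The next proposition is the main step of the topological argument.

\begin{proposition}\label{prop:persist}
Let $S$ and $X$ be saturated, with $\|[S]+[X]\|=\|[S]\|+\|[X]\|$. Suppose that they have the same boundary slope on $T$, that $S$ is coherent on $T$, and that $X$ is incoherent on $T$. Then some annulus of $T\spl\partial S$ is a cusp of $\Guts(S)$.
\end{proposition}

\begin{proof}
Place $S$ and $X$ as in Lemma \ref{lem:sum}. Some curve $\delta$ of $\partial X\cap T$ has direction opposite to the curves of $\partial S\cap T$. Let $A$ be the annulus of $T\spl\partial S$ that contains $\delta$, and suppose that $A$ is not a cusp of the guts. By Lemma \ref{lem:dichotomy} there is a rectangle at $A$. We take it transverse to $X$, with each vertical side crossing each curve of $\partial X\cap A$ once.

Lift the rectangle to $\tilde M$, and extend it slightly across its horizontal sides to a rectangle $Q$. Its vertical sides lie on distinct components $E,E'$ of $\partial\tilde M$, because the horizontal sides are essential arcs. Take the $n$ copies of $S$ so close together that $Q$ crosses all of them at both its top and its bottom.

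Let $f_X$ be an integer-valued function on the complement of the sheets of $X$ that increases by one across each sheet in the positive direction. Define $f_S$ in the same way for the $n$ copies of $S$, with $f_S=0$ in the middle of $Q$. Then $f_S=n$ on the top side of $Q$ and $f_S=-n$ on the bottom side, while $f_X|_Q$ is bounded independently of $n$. The sheets of $Y_n$ are obtained by smoothing the frontiers of the sets $\{f_S+f_X>j\}$.

As we go up the side $Q\cap E$, the function $f_S+f_X$ drops from some value $j+1$ to $j$ at the lift of $\delta$. Here $j$ does not depend on $n$. For large $n$, the frontier of $\{f_S+f_X>j\}$ misses the top and bottom of $Q$, and it also meets $Q\cap E$ at a point where the function rises. Follow the arcs of the smoothed frontier in $Q$ that start at these two points. By Lemma \ref{lem:sum}, they lie in sheets of a tight surface. Neither arc returns to $E$, since a sheet meets $E$ in at most one line. So both end on $E'$. They start on lines of opposite directions, which contradicts Lemma \ref{lem:sheets}.
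\end{proof}

\section{3-Cusped Manifolds of Volume Less Than $2V_8$}\label{sec:three}

In this section $\partial M=T_1\cup T_2\cup T_3$ and $\Vol(M)<2V_8$, except in the proof of Theorem \ref{thm:libroid}. A class $z$ \emph{vanishes} on $T_i$ if the component of $\partial z$ in $H_1(T_i;\Q)$ is zero. Let $I_i$ be the set of classes carried by a tight surface that is incoherent on $T_i$.

\begin{definition}
A \emph{basic sutured manifold} is a connected orientable hyperbolic 3-manifold of finite volume whose totally geodesic boundary has two components $R_+$ and $R_-$, each of area $2\pi$, such that every annular cusp joins $R_+$ to $R_-$. Torus cusps are allowed.
\end{definition}

Thus $R_+$ and $R_-$ are both 3-punctured spheres or both once-punctured tori.

\begin{lemma}\label{lem:two}
If $i\ne j$, then $I_i\cap I_j=\emptyset$.
\end{lemma}

\begin{proof}
Suppose that a class $z$ is carried by tight surfaces $X_i$ and $X_j$, incoherent on $T_i$ and $T_j$ respectively. Saturate them. We claim that a single tight surface is incoherent on both tori. If neither $X_i$ nor $X_j$ is, then $X_j$ either misses $T_i$ or is coherent on it. In the latter case $z$ does not vanish on $T_i$, so it determines the slope of both surfaces there. Hence $T_i$ is compatible, and likewise $T_j$. Lemma \ref{lem:sum} now gives the surface that we want.

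After saturating this surface, its guts have at least four annular cusps by Lemma \ref{lem:incoherent}. This contradicts Lemma \ref{lem:small}.
\end{proof}

\begin{proposition}\label{prop:alternative}
There is a nonzero class $v$ with one of the following properties.
\begin{enumerate}[\rm(1)]
\item Some torus $T\subset\partial M$ is disjoint from every tight surface carrying $v$.
\item For every saturated surface $S$ carrying $v$, $\Guts(S)$ is a basic sutured manifold with three annular cusps, all of which are sutures.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that (1) fails for all $v$. Then a nonzero class that vanishes on $T_i$ is carried by a tight surface meeting $T_i$, and so lies in $I_i$. By Lemma \ref{lem:two}, no nonzero class vanishes on two tori.

Since $H_2(M,\partial M;\Q)$ has dimension at least 3, there is for $i=1,2$ a nonzero class $z_i$ vanishing on $T_i$. Let $c_i$ be the slope on $T_i$ of a tight surface that carries $z_i$ and meets $T_i$. Then $c_i\ne0$ in $H_1(M;\Q)$. Otherwise $c_i$ would be the boundary of a class vanishing on the other two tori.

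Choose a nonzero class $w$ with intersection numbers $w\cdot c_1=w\cdot c_2=0$. By Lemma \ref{lem:two} we may assume that $w\notin I_1$. Then $w$ does not vanish on $T_1$. So every rational class on the segment from $z_1$ to $w$, other than $z_1$, has as its boundary on $T_1$ a nonzero multiple of $c_1$. Subdivide the segment at rational classes $z_1=v_0,v_1,\dots,v_k=w$ so that the norm is linear on each piece. Let $j$ be the first index with $v_j\notin I_1$. We show that $v=v_j$ satisfies (2).

The class $v_{j-1}$ is carried by a saturated surface $X$ that is incoherent on $T_1$ with slope $c_1$. Any saturated $S$ carrying $v_j$ is coherent on $T_1$ with slope $c_1$. By Proposition \ref{prop:persist}, some annulus $A\subset T_1$ is a cusp of $G=\Guts(S)$, and $A$ is a suture. By Lemma \ref{lem:small}, $\partial_0G$ then consists of two components $F_\pm\subset R_\pm$, each of Euler characteristic $-1$.

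If $A$ were the only suture of $G$, its core $c_1$ would bound a subsurface of $\partial G$, although $c_1\neq0$ in $H_1(M;\Q)$. So there are at least two sutures, and $F_+$ and $F_-$ are 3-punctured spheres. Their third boundary curves can only be joined to each other. Hence $G$ has three annular cusps, and all of them are sutures.
\end{proof}

In case (1), no tight surface carrying $v$ has a compressing annulus ending on $T$. By Lemma \ref{lem:dichotomy}, $T$ is then a cusp of the guts of every such surface. The next lemma is a variant of the argument for \cite[Proposition 3.2]{Zh}.

\begin{lemma}\label{lem:torus}
In case \textup{(1)} of Proposition \ref{prop:alternative}, there is a tight surface whose guts form a basic sutured manifold with a torus cusp.
\end{lemma}

\begin{proof}
By tubing, $v$ is carried by tight surfaces that are not incoherent on any torus. Among these choose $X$ with the greatest number of pairwise non-parallel components. This is possible by Kneser--Haken finiteness. Let $N=M\spl X$ and $G=\Guts(X)$. Then $G$ is connected and has $T$ as a cusp.

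Suppose that an annular cusp $A$ of $G$ is not a suture, say $\partial A\subset R_+$. It is not a component of $P$, so it is an essential annulus in $(N,\partial_0N)$. Cut $R_+$ along $\partial A$, attach two parallel copies of $A$, and push the result off $\partial_0N\cup A$ into $N\spl A$. Discard any annulus or torus components, and call what remains $X'$. It is disjoint from $X$, homologous to $X$, and has the same Euler characteristic. So $X\cup X'$ is tight, carries $v$, and is not incoherent on any torus.

Let $F$ be the component that contains the copy of $A$ on the side of $G$. It contains a copy of a component of $\partial_0G$, so it was not discarded. By the choice of $X$, there is a product region $W$ between $F$ and a component $F_0$ of $X$, and we may take $W\cap X=F_0$. One side of $F$ faces the connected set obtained from $G$ by removing a collar, and this set contains $T$. Since $W$ cannot contain $T$, it lies on the other side of $F$, and therefore contains $A$. But an incompressible annulus in $W$ with both boundary curves on $F_0$ is parallel into $F_0$. This is a contradiction.

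So all annular cusps of $G$ are sutures. There is at least one. Otherwise $\partial_0G$ would be a closed surface of genus 2, and hence a null-homologous component of $X$. Thus $\partial_0G$ meets both $R_+$ and $R_-$, and $G$ is basic by Lemma \ref{lem:small}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:libroid}]
A libroid class is carried by a tight surface with empty guts, namely by a facet surface in the terminology of \cite{Zh}. This is all that we use. Suppose that $\Vol(M)<2V_8$, let $v$ be as in Proposition \ref{prop:alternative}, and let $F$ be any tight surface carrying $v$. It is enough to show that $\Guts(F)\ne\emptyset$. We have seen this in case (1).

In case (2), saturate $F$ to obtain $S$, and let $G=\Guts(S)$. Up to isotopy, $F$ is recovered from $S$ by tubings inside a thin collar of the tori that meet $S$. Removing this collar from $G$ leaves a copy of $G$ in $M\spl F$. It is cut off by incompressible annuli running from $R_+$ to $R_-$. These double to incompressible tori, so the double of $M\spl F$ has a hyperbolic piece. Hence $\Guts(F)\neq\emptyset$.

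The Borromean rings complement has volume $2V_8$. It is the complement in the flat 3-torus of three disjoint circles parallel to the coordinate axes. A nonzero class is carried by a union of parallel flat tori, punctured by the circles that they cross. We can arrange that the other circles lie in distinct complementary regions. The surface is norm-minimizing, since it becomes a union of fibers when these other circles are filled in. Each complementary region is a product with at most one level curve removed. So every class is libroid.
\end{proof}

\section{Volume of Acylindrical Sutured Manifolds}\label{sec:volume}

\begin{theorem}\label{thm:basic}
There are two non-isometric basic sutured manifolds $N_1$ and $N_2$ of volume $\Vm$, each obtained by cutting $\Mag$ along a 3-punctured sphere with one puncture on each cusp. Every other basic sutured manifold has volume greater than $2\pi\cdot0.849=5.3344\ldots$.
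\end{theorem}

Theorem \ref{thm:sutured} follows at once. Indeed $\chi(R_+)=\chi(R_-)$ for a taut sutured manifold. If this number is $-1$ then $N$ is basic, and otherwise $\Vol(N)\ge2V_8$ by Theorem \ref{thm:Miyamoto}.

For the rest of this section $N$ is a basic sutured manifold and $\Gamma=\pi_1N$. All statements hold equally with $R_+$ and $R_-$ exchanged.

\subsection{Shadows and collars}

The universal cover $\tilde N\subset\HH^3$ is a convex set bounded by disjoint planes. We call them \emph{positive} or \emph{negative} according as they cover $R_+$ or $R_-$. Two of these planes either have a common perpendicular or are tangent at infinity, at a lift of an annular cusp. So \emph{planes of the same sign are never tangent}. No nontrivial element of $\Gamma$ preserves an unordered pair of non-tangent planes, since it would fix the midpoint of their common perpendicular.

The \emph{shadow} of a plane $D$ on a plane $C$ is its orthogonal projection to $C$. If $D$ is tangent to $C$, the shadow is an open horodisk. If $D$ is at distance $\ell>0$, it is an open disk whose radius $r$ satisfies
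\[
\tau:=e^{-r}=\tanh(\ell/2).
\]
We define the \emph{size} of this disk to be its area divided by $\pi$, which is
\[
\omega=\tau+\tau^{-1}-2.
\]
The shadows on $C$ are pairwise disjoint, since they are the projections of the disjoint round disks at infinity that lie behind the other planes. They descend to disjoint embedded cusp neighborhoods and disks in $R_+$. The disks in $R_+$ correspond to the $\Gamma$-orbits of ordered pairs $(C,D)$ of non-tangent planes with $C$ positive.

Put a lift of an annular cusp at $\infty$ in the upper half-space. Suppose that its two planes are at Euclidean distance $w$, and that its stabilizer is generated by a translation of length $l$. Then it contributes a cusp neighborhood of area $l/w$ to each of $R_+$ and $R_-$. So the cusp neighborhoods have the same total area in $R_+$ and in $R_-$. We write this area as
\[
\pi h=2\sigma.
\]
If $\omega_1,\omega_2,\dots$ are the sizes of the disks in $R_+$, then
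\begin{equation}\label{eq:pack}
h+\sum_j\omega_j\le2.
\end{equation}

Fix $u\in(0,1/\sqrt2\,]$, and set
\[
t_0=\artanh u,\qquad s=\sinh^2t_0,\qquad K=t_0+\sinh t_0\cosh t_0,\qquad\omega_u=u+u^{-1}-2.
\]
Define $\varphi(\omega)=0$ for $0\le\omega\le\omega_u$. For $\omega\ge\omega_u$, that is for $\tau\le u$, define
\begin{equation}\label{eq:phi}
\varphi(\omega)=\frac s\tau+\artanh\tau-K
=s\Big(1+\frac\omega2+\sqrt{\omega+\frac{\omega^2}4}\,\Big)+\frac14\log\Big(1+\frac4\omega\Big)-K.
\end{equation}
In this range $\varphi'(\omega)=(1+q)(s-q)$, where $q=\tau^2/(1-\tau^2)$ decreases from $s$ to $0$ as $\omega$ grows. Since $s\le1$, the function $\varphi$ is convex with $0\le\varphi'\le s$. In particular $\sum\varphi(\omega_j)\le\varphi(\sum\omega_j)$ for any family of sizes.

Let $V_+$ be the volume of the set of points of $N$ that are closer to $R_+$ than to $R_-$, and define $V_-$ similarly.

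\begin{lemma}\label{lem:collar}
We have $V_+/\pi\ge K-sh-\sum_j\varphi(\omega_j)$.
\end{lemma}

\begin{proof}
Let $p$ lie on a positive plane $C$, and let $p_t$ be the point at distance $t$ along the inward normal at $p$. For another plane $D$ at distance $\ell\ge0$ from $C$, the signed distance $d$ from $p_t$ to $D$ satisfies
\[
\sinh d=\cosh t\,\sinh d(p,D)-\sinh t\cosh\ell.
\]
If $\ell>0$, then $\sinh d(p,D)=\sinh\ell\cosh\rho$, where $\rho$ is the distance from $p$ to the center of the shadow. Thus $d\le t$ exactly when $\cosh\rho\le\tau^{-1}\tanh t$. This describes a disk of area $2\pi(\tau^{-1}\tanh t-1)_+$.

If $\ell=0$, then $\sinh d(p,D)=e^\beta$, where $\beta$ is the signed distance from $p$ to the shadow. Thus $d\le t$ exactly when $e^\beta\le2\tanh t$. Modulo the cusp group, this describes a region whose area is $2\tanh t$ times that of the shadow.

For all $p$ outside these regions, $p_t$ lies in $\tilde N$ and $p$ is its unique nearest boundary point. Therefore
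\[
V_+\ge\int_0^{t_0}\Big(2\pi-2\pi h\tanh t-\sum_j2\pi\big(\tau_j^{-1}\tanh t-1\big)_+\Big)\cosh^2t\,dt.
\]
The three terms integrate to $\pi K$, $\pi sh$ and $\pi\sum_j\varphi(\omega_j)$.
\end{proof}

\subsection{Arcs}

An \emph{arc} on $R_-$ is an unoriented complete geodesic, not necessarily simple, that goes out a cusp at both ends. A lift of it lies in a negative plane $H$ and joins the points where $H$ touches two positive planes $C$ and $B$. We denote the arc by $(H;C,B)$. Its \emph{weight} is $x=e^{-\delta}$, where $\delta>0$ is the distance between the shadows of $C$ and $B$ on $H$. Two arcs on $R_-$ are \emph{equivalent} if their unordered pairs $\{C,B\}$ lie in the same $\Gamma$-orbit. Put
\[
\alpha(x)=(1-x)^{1/2}+(1-x)^{-1/2}-2.
\]

\begin{lemma}\label{lem:arcs}
Let $(H;C,B)$ be an arc on $R_-$ of weight $x$.
\begin{enumerate}[\rm(1)]
\item Its equivalence class determines two distinct disks in $R_+$, each with $\tau=\sqrt{1-x}$ and so of size $\alpha(x)$. Different classes determine different disks, and equivalent arcs have the same weight.
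\item The arcs in its class correspond bijectively to the planes tangent to both $C$ and $B$.
\item Let $H'\ne H$ be another such plane. Then $(C;H,H')$ and $(B;H,H')$ are distinct equivalent arcs on $R_+$. Their weight $x'$ satisfies
\[
x'\sin^2(\theta/2)=1-x,
\]
where $\theta$ is the angle between the directions of the shadows of $H$ and $H'$ on $C$, seen from the center of the shadow of $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
The two disks correspond to the ordered pairs $(C,B)$ and $(B,C)$. Their distinctness, part (2), and the distinctness in (3) all hold because pairs of planes of the same sign have trivial stabilizer.

Make $C$ and $H$ vertical planes at Euclidean distance 1. Then $B$ is a hemisphere between them that touches $H$, and its Euclidean diameter is $x$. Its shadow on $C$ extends from height $1-x$ to height $1$. So $e^{-2r}=1-x$, and this shadow is tangent to the shadow of $H$.

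Finally, consider two horodisks at distance $r$ from a point, in directions making an angle $\theta$. Their distance $\delta'$ satisfies $e^{\delta'}=e^{2r}\sin^2(\theta/2)$. This gives the formula in (3).
\end{proof}

By \eqref{eq:pack}, the weights $x_1,x_2,\dots$ of pairwise inequivalent arcs on $R_-$ satisfy
\begin{equation}\label{eq:area}
\frac h2+\sum_i\alpha(x_i)\le1.
\end{equation}
Since $\alpha'(x)=\frac x2(1-x)^{-3/2}$, all Taylor coefficients of $\alpha$ at $0$ are nonnegative. Also $x^3/\alpha(x)=\tau(1-\tau)(1+\tau)^3$ with $\tau=\sqrt{1-x}$. This is largest at $\tau=(1+\sqrt6)/5$, where it equals $1.032\ldots$. Hence
\begin{equation}\label{eq:cubic}
\alpha(x)\ge0.96\,x^3.
\end{equation}

\subsection{Three equivalent arcs}

\begin{proposition}\label{prop:rigid}
Up to isometry, at most two basic sutured manifolds have three distinct equivalent arcs on one boundary component.
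\end{proposition}

\begin{proof}
Suppose that three negative planes $H_0,H_1,H_2$ are tangent to both $C$ and $B$, and let $x$ be the weight of the arcs $(H_i;C,B)$. The center of each of the two corresponding disks in $R_+$ has at least three nearest horodisks. So these centers are dual to two distinct cells of the Epstein--Penner decomposition \cite{EP} of $R_+$ determined by the cusp neighborhoods. As $R_+$ has area $2\pi$, both cells are ideal triangles and there are no others.

The sides of these triangles are the arcs $(C;H_i,H_j)$ and $(B;H_i,H_j)$. By Lemma \ref{lem:arcs}(3), each of the three edges of the triangulation is equivalent to another one. So all three are equivalent, and they have a common weight $x'$. The three angles $\theta$ are then equal, hence equal to $2\pi/3$, and $\frac34x'=1-x$.

Now $R_+$ also has three equivalent arcs. The same argument applies to the pair $\{H_0,H_1\}$, whose common tangent planes include $C$ and $B$. It gives $\frac34x=1-x'$. Therefore $x=x'=4/7$.

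Let $e_+$ be the orbit of the common perpendicular of $C$ and $B$, and $e_-$ the orbit of that of $H_0$ and $H_1$. For the four planes $C,B,H_i,H_j$, take the convex hull of the two common perpendiculars and the four points of tangency. It lies in $\tilde N$ by convexity. It is a truncated tetrahedron whose shape is determined by $x=x'=4/7$. It has four triangular faces in $\partial\tilde N$ and four quadrilateral faces. Each quadrilateral contains exactly one of the two common perpendiculars, and the dihedral angle along these is $2\pi/3$.

Consider all $\Gamma$-translates of these tetrahedra. Exactly three surround each lift of $e_+$, and exactly three surround each lift of $e_-$. So every quadrilateral face is shared by two of them, lying on opposite sides. There are three orbits of tetrahedra. Gluing three copies accordingly gives a complete hyperbolic manifold with geodesic boundary, together with a local isometry to $N$. This map is a covering. It has degree one, since the twelve triangular faces have total area $12\cdot\pi/3=4\pi$. So $N$ is the union of the three tetrahedra.

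It remains to count gluings. Orient $N$, $e_+$ and $e_-$. In each tetrahedron, the directions of $e_+$ and $e_-$ order the four planes and so define an orientation. Give the tetrahedron the sign $+$ or $-$ according as this agrees with the orientation of $N$ or not. The face pairings are determined by the three signs and by the cyclic orders of the tetrahedra around $e_+$ and around $e_-$.

Reversing the orientations of both $N$ and $e_-$ reverses the first cyclic order and changes nothing else. So we may assume that the two orders agree. Reversing the orientation of $N$ alone keeps them in agreement and changes all the signs. This leaves two possibilities: the three signs are all equal, or they are not.
\end{proof}

\subsection{At most two arcs in each class}

In this subsection we assume that every equivalence class of arcs has at most two elements.

\begin{lemma}\label{lem:cases}
There are inequivalent arcs on $R_-$ with weights $x\ge y$ such that
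\begin{equation}\label{eq:linear}
2x+y\ge\tfrac5{16}\sigma^2
\end{equation}
and one of the following holds.
\begin{enumerate}[\rm(A)]
\item $x+y\ge\frac29\sigma^2$.
\item With $m=\sigma^2/16$, there is $\kappa\in[0,\frac13]$ such that $x=2m(1-\kappa^2)$ and $y=m(1+\kappa)^2$, and a third arc, inequivalent to both, has weight $m(1-\kappa)^2$.
\item $x=a^2/4\le\frac47$ and $x+y=a(\sigma-a)$ for some $a>\frac23\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Divide $R_-$ into two ideal triangles along three arcs. If $R_-$ is a 3-punctured sphere, use the three simple arcs that join distinct cusps. In all cases both triangles have the three arcs as sides. So the horocycles bounding the shadows cut the corners of each triangle in the same lengths $a\ge b\ge c$. We have $\sigma=a+b+c$, and the three arcs have weights $ab$, $ac$ and $bc$; see \cite{Pe}.

On a once-punctured torus, the Ptolemy relation shows that flipping the arc of weight $bc$ gives an arc of weight $a^2bc/(b+c)^2$. This is larger than $bc$ if $a>b+c$. Only finitely many arcs have weight above a given positive number, so after some flips we may assume that $a\le b+c$. On a 3-punctured sphere, the simple arc from the cusp with corner $a$ to itself has weight $a^2/4$. Thus there is a fourth arc, of weight $a^2/4$, whenever $b=c$ or $R_-$ is a 3-punctured sphere.

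\smallskip
\emph{Suppose that $a\le\frac23\sigma$.} Since $a\ge\sigma/3$, we have $ab+ac=a(\sigma-a)\ge\frac29\sigma^2$. If these two arcs are inequivalent, then (A) holds, and (A) implies \eqref{eq:linear}.

Otherwise $b=c$ and $b\le a\le4b$. The arcs of weights $b^2$ and $a^2/4$ do not belong to the class of the first two, which is already full. They are also inequivalent to each other. For if they were equivalent, both would have weight $\sigma^2/16$. By Lemma \ref{lem:arcs}(3), some arc on $R_+$ would have weight at least $1-\sigma^2/16$. Then \eqref{eq:area} for $R_+$ would give
\[
3\ge\frac\sigma\pi+\frac\sigma4+\frac4\sigma\ge2\sqrt{\frac4\pi+1}>3.
\]
Since $b+a/2=\sigma/2$, we can write $\{b,a/2\}=\{\frac\sigma4(1\pm\kappa)\}$ with $0\le\kappa\le\frac13$. So (B) holds, and $2x+y=m(5+2\kappa-3\kappa^2)\ge5m$.

\smallskip
\emph{Suppose that $a>\frac23\sigma$.} Then $R_-$ is a 3-punctured sphere, and
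\[
\tfrac14a^2+ab\ge\tfrac14a(2\sigma-a)\ge\tfrac29\sigma^2.
\]
If these two arcs are inequivalent, then (A) holds. Otherwise $a=4b$, and the arc of weight $ac$ is not in their class. Put $x=a^2/4$ and $y=ac$. Then $x+y=a(\sigma-a)$. Also $a<\frac45\sigma$, so $2x+y=a(\sigma-\frac34a)\ge\frac8{25}\sigma^2$, which gives \eqref{eq:linear}.

To obtain (C) we must show that $x\le4/7$. Suppose not. The surface $R_+$ is a 3-punctured sphere with the same corner lengths $a,b,c$. It contains two disjoint embedded disks of radius $r$, where $e^{-2r}=1-x$, which miss the cusp neighborhoods. We have
\[
ae^r=2\sqrt{\frac x{1-x}}>\frac4{\sqrt3},\qquad\sinh r=\frac x{2\sqrt{1-x}}>\frac2{\sqrt{21}}.
\]
Cut $R_+$ along its arc of weight $a^2/4$ into two punctured monogons. Each is the region $|\operatorname{Re}z|\le1$, $|z|\ge1$ of the upper half-plane, with its vertical sides identified. The horodisks at $\pm1$ have Euclidean diameter $a$. The horodisk at $\infty$ begins at height $1/b$ in the first monogon and at height $1/c$ in the second.

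Let $z=\xi+i\eta$ be the center of one of the disks, say with $\xi\ge0$. The disk misses the horodisk at $1$, so $|z-1|^2/\eta\ge ae^r>4/\sqrt3$. If $\eta\le1$, then $(1-\xi)^2\le1-\xi^2\le\eta^2$, and the left side is at most $2$. So $\eta>1$ and $\eta+1/\eta>4/\sqrt3$, which means that $\eta>\sqrt3$. In the first monogon we would have $\eta\le e^{-r}/b=4/(ae^r)<\sqrt3$. Hence both centers lie in the second monogon.

Each disk misses its translate by $2$, so $\eta\le1/\sinh r<\sqrt{21}/2$. The two centers have lifts whose real parts differ by at most 1. Their distance $d$ therefore satisfies
\[
\sinh\frac d2\le\frac{\sqrt{1+(\sqrt{21}/2-\sqrt3)^2}}{2\sqrt3}<0.34<\sinh r.
\]
So the disks overlap, a contradiction.
\end{proof}

From now on $x$ and $y$ are as in Lemma \ref{lem:cases}.

\begin{lemma}\label{lem:large}
If $h\ge1.39$, then $x\le5/8$ and $h<1.4165$.
\end{lemma}

\begin{proof}
We have $\sigma>2.1834$, and the sum $\sum\alpha(x_i)$ in \eqref{eq:area} is at most $0.305$. Since $\alpha(2/3)>0.309$, this gives $x<2/3$. Suppose that $x>5/8$, so that $\alpha(x)>0.2453$ and we are not in case (C). In case (A), $y>1.059-2/3>0.39$, and $\alpha(0.39)>0.0613$. In case (B), by convexity in $\kappa$, the other two arcs contribute at least $2\alpha(m)\ge2\alpha(0.297)>0.0622$. In both cases the sum exceeds $0.305$. Hence $x\le5/8$.

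Now suppose that $h\ge1.4165$. Then $\sigma>2.225$, and the sum is at most $0.29175$. In case (A), the sum is at least $2\alpha(\sigma^2/9)\ge2\alpha(0.55)>0.32$. In case (C), we have $\sigma/2<a\le4/\sqrt7$, so
\[
x+y\ge\frac4{\sqrt7}\Big(2.225-\frac4{\sqrt7}\Big)>1.078,
\]
and the sum is at least $2\alpha(0.539)>0.30$.

In case (B), we have $m>m_0=0.309$. So the sum is at least
\[
F(\kappa^2)=\alpha\big(2m_0(1-\kappa^2)\big)+\alpha\big(m_0(1+\kappa)^2\big)+\alpha\big(m_0(1-\kappa)^2\big).
\]
The first term is convex in $\kappa^2$, and the other two add up to a power series in $\kappa^2$ with nonnegative coefficients. So $F$ is convex. Using $\alpha''(x)=\frac14(2+x)(1-x)^{-5/2}$, we find
\begin{align*}
F(0)&=\alpha(0.618)+2\alpha(0.309)>0.3045,\\
F'(0)&=-2m_0\alpha'(2m_0)+2m_0\alpha'(m_0)+4m_0^2\alpha''(m_0)\\
&>-0.8089+0.1662+0.5554>-0.088.
\end{align*}
As $\kappa^2\le1/9$, it follows that $F(\kappa^2)>0.294$. So all three cases are impossible.
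\end{proof}

\begin{proposition}\label{prop:estimate}
If every equivalence class of arcs has at most two elements, then $V_\pm>0.849\,\pi$.
\end{proposition}

\begin{proof}
It is enough to treat $V_+$. Write $\Phi=\sum_j\varphi(\omega_j)$. By Lemma \ref{lem:collar}, we need to find $u$ with $K-sh-\Phi>0.849$.

The two arcs of Lemma \ref{lem:cases} give four disks in $R_+$, of total size $\Omega=2\alpha(x)+2\alpha(y)$. By \eqref{eq:cubic}, H\"older's inequality and \eqref{eq:linear},
\[
\Omega\ge1.92\,(x^3+y^3)\ge\frac{1.92\,(2x+y)^3}{(1+2\sqrt2)^2}\ge\frac{1.92}{(1+2\sqrt2)^2}\Big(\frac{5\pi^2}{64}\Big)^3h^6\ge0.06\,h^6.
\]
The tangent lines at $h=1$ and $h=1.2$ give
\begin{equation}\label{eq:tangents}
\Omega\ge0.36h-0.3,\qquad\text{and}\qquad\Omega\ge0.179+0.89(h-1.2)\ \text{ if }h\ge1.2.
\end{equation}
Put $Z=2-h$. By \eqref{eq:pack} and the superadditivity of $\varphi$,
\begin{align}
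\Phi&\le\varphi(Z-\Omega)&&\text{if }\alpha(x)\le\omega_u,\label{eq:cost1}\\
\Phi&\le2\varphi(\alpha(x))+\varphi(Z-2\alpha(x))&&\text{in all cases}.\label{eq:cost2}
\end{align}

We use two values of $u$. For $u=4/7$ we have $s=16/33$, $K=1.498126\ldots$ and $\omega_u=9/28$. For $u=5/8$ we have $s=25/39$, $K=1.758809\ldots$ and $\omega_u=0.225=\alpha(39/64)$. The following table is computed from \eqref{eq:phi}. Its fourth and fifth columns are rounded to five places, and its last column is a lower bound for their difference.
\[
\begin{array}{c|c|c|c|l|c}
\text{row}&u&h&K-sh&\text{bound for }\Phi&\text{difference}\\\hline
1&4/7&5/6&1.09409&\varphi(7/6)=0.23676&0.8573\\
2&4/7&1.2&0.91631&\varphi(0.668)=0.06280&0.8534\\
3&5/8&1.2&0.98958&\varphi(0.621)=0.12596&0.8636\\
4&5/8&1.4165&0.85080&\varphi(0.212)=0&0.8507\\
5&5/8&1.2&0.98958&2\varphi(0.4)=0.07021&0.9193\\
6&5/8&1.39&0.86778&2\varphi(0.305)=0.01809&0.8496\\
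7&5/8&1.4165&0.85080&2\varphi(\alpha(5/8))=0.00138&0.8494
\end{array}
\]
By Lemma \ref{lem:large}, the following five cases cover all possibilities.

\smallskip
\emph{Case 1: $h\le5/6$.} Take $u=4/7$. We have $\Phi\le\varphi(2-h)$. The function $K-sh-\varphi(2-h)$ is nonincreasing in $h$, because $\varphi'\le s$. So row 1 gives the result.

\smallskip
\emph{Case 2: $5/6\le h\le1.2$.} Take $u=4/7$. If $\alpha(x)>\omega_u$, then \eqref{eq:cost2} and convexity give
\[
\Phi\le\varphi(\alpha(x))+\varphi(Z-\alpha(x))\le\varphi(\omega_u)+\varphi(Z-\omega_u)=\varphi(Z-\omega_u).
\]
Here $\omega_u>0.36h-0.3$. Together with \eqref{eq:cost1} and \eqref{eq:tangents}, this shows that $\Phi\le\varphi(2.3-1.36h)$ whatever the value of $x$. The resulting lower bound for $K-sh-\Phi$ is concave in $h$. Rows 1 and 2 are its values at the endpoints.

\smallskip
\emph{Case 3: $1.2\le h\le1.4165$ and $x\le39/64$.} Take $u=5/8$. By \eqref{eq:cost1} and \eqref{eq:tangents}, $\Phi\le\varphi(0.621-1.89(h-1.2))$. The lower bound is again concave in $h$, and rows 3 and 4 check the endpoints.

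\smallskip
\emph{Case 4: $1.2\le h\le1.39$ and $x>39/64$.} Take $u=5/8$. The right side of \eqref{eq:cost2} is a convex function of $\alpha(x)\in[0.225,Z/2]$. Its values at the endpoints are $\varphi(Z-0.45)$ and $2\varphi(Z/2)$, and $Z-0.45\le Z/2$. So $\Phi\le2\varphi(1-h/2)$. The lower bound is concave in $h$, and rows 5 and 6 check the endpoints.

\smallskip
\emph{Case 5: $1.39\le h\le1.4165$ and $39/64<x\le5/8$.} Take $u=5/8$. Here $Z-2\alpha(x)\le0.16<\omega_u$, so \eqref{eq:cost2} gives $\Phi\le2\varphi(\alpha(5/8))$. Row 7 gives the result.
\end{proof}

\subsection{The two minimizers}

\begin{proof}[Proof of Theorem \ref{thm:basic}]
By Propositions \ref{prop:rigid} and \ref{prop:estimate}, at most two basic sutured manifolds have volume at most $2\pi\cdot0.849$. Since $\Vm<2\pi\cdot0.849$, it is enough to find two non-isometric ones by cutting $\Mag$.

The 3-chain link is the $(2,2,2)$ pretzel link. Let $\mu_i,\lambda_i$ be the meridian and longitude of its $i$-th component. The first component bounds a disk that each other component punctures once. This gives a 3-punctured sphere $F_1$ with slopes $\lambda_1,\mu_2,\mu_3$. The pretzel surface gives another one, $F_2$, which is invariant under the symmetry of order 3 that permutes the components. With the orientation induced by $F_2$, the three linking numbers are all $1$ or all $-1$. So $F_2$ has slopes $\lambda_i\pm2\mu_i$.

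Both surfaces are homologically nontrivial with $\chi=-1$, hence essential, and so each can be made totally geodesic. Cutting along $F_k$ gives a basic sutured manifold $N_k$ of volume $\Vm$.

Scale each cusp torus of $\Mag$ to have area 1. The shapes of the annular cusps of $N_k$ determine the lengths of the three slopes of $F_k$. If $N_1$ and $N_2$ were isometric, the symmetry of order 3 would give $|\lambda_1|=|\mu_1|=|\lambda_1\pm2\mu_1|$. This forces $\lambda_1$ and $\mu_1$ to be parallel vectors, which is absurd.
\end{proof}

\section{Volume of Orientable Hyperbolic 3-Manifolds with 3 Cusps}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $M$ has 3 cusps and that $\Vol(M)\le\Vm$. We show that $M$ is isometric to $\Mag$. Since $\Vm<2V_8$, Proposition \ref{prop:alternative} applies.

In case (1), Lemma \ref{lem:torus} gives a surface whose guts form a basic sutured manifold with a torus cusp. Neither $N_1$ nor $N_2$ has a torus cusp. So Theorems \ref{thm:AST} and \ref{thm:basic} give $\Vol(M)>\Vm$, a contradiction.

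Thus we are in case (2), and there is a saturated surface $S$ such that $G=\Guts(S)$ is basic. By the same two theorems,
\[
\Vol(M)\ge\Vol(G)\ge\Vm.
\]
So equality holds throughout, and $G$ is $N_1$ or $N_2$. In particular the cusps of $G$ are three annuli.

We claim that each torus $T\subset\partial M$ contains a cusp of $G$. Suppose that $T$ does not. By Lemma \ref{lem:dichotomy}, $S$ meets $T$, and every annulus of $T\spl\partial S$ lies in the vertical boundary of the window. Let $O$ be the orbifold obtained by filling $T$ along the slope of $\partial S$, with cone angle $2\pi/n$ along the core. For large $n$, it is hyperbolic and $\Vol(O)<\Vol(M)$ \cite{Th79,NZ}.

Cap off $S$ in $O$ with meridian disks. The complement of the capped surface has the same decomposition as $M\spl S$, except that some boundary circles of the base of the window are capped by disks with a cone point of order $n$. For large $n$, all components of this base and of the capped surface still have negative orbifold Euler characteristic.

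Let $M'\to O$ be an orientable manifold cover of finite degree $d$, and let $S'$ be the preimage of the capped surface. Then $M'\spl S'$ is glued along annuli from solid tori, $T^2\times I$'s, covers of $G$, and $I$-bundles over surfaces of negative Euler characteristic. In each piece, the gluing annuli and the part of $S'$ are incompressible, and no disk has boundary made of one essential arc of a gluing annulus and one arc of $S'$. This is clear for the $I$-bundles, and the other pieces inherit it from $M\spl S$. So $S'$ is essential, and the preimage of $G$ is part of its guts. Theorem \ref{thm:AST} gives $d\Vol(O)\ge d\Vol(G)$. Hence $\Vol(M)>\Vol(G)$, a contradiction. This proves the claim.

It follows that all three cusps of $G$ lie in $\partial M$, one in each torus. So $G$ is a component of $M\spl S$, and some component $F$ of $S$ is a 3-punctured sphere with one puncture on each cusp of $M$. Make $F$ totally geodesic. Then $M\spl F$ is a basic sutured manifold of volume $\Vm$, so it is isometric to $N_k$ for $k=1$ or $2$.

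Both $M$ and $\Mag$ are therefore obtained from $N_k$ by an isometry $R_+\to R_-$ that closes each annular cusp up into a torus and gives an orientable manifold. There is only one such isometry, since an orientation-preserving isometry of a 3-punctured sphere that fixes each cusp is the identity. Hence $M$ is isometric to $\Mag$.
\end{proof}

\end{document}
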